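# A symmetric group algebra that is not rigidly symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solvable locally compact group $G$ such that $L^1(G)$ is symmetric, while $L^1(G)\otimes_\gamma A$ is symmetric only for C\*-algebras $A$ of type I. This answers the Leptin–Poguntke problem for group algebras in the negative. The example also shows that a direct product of two symmetric groups need not be symmetric. For discrete groups we prove that the problem has a positive answer. We also show that a discrete group is quasi-Hermitian if and only if it has subexponential growth.

## 1. Introduction

A Banach $*$-algebra $\mathcal B$ is *symmetric* if every $b^*b$ has spectrum in $[0,\infty)$. It is *rigidly symmetric* if the projective tensor product $\mathcal B\otimes_\gamma A$ is symmetric for every C\*-algebra $A$. A locally compact group $G$ is called symmetric (or Hermitian), respectively rigidly symmetric, if $L^1(G)$ is. Rigid symmetry is the hypothesis behind Wiener's lemma for convolution-dominated operators [FGL].

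In 1979 Leptin and Poguntke [LP] asked whether symmetry implies rigid symmetry. Lee, Samei and Wiersma [LSW] answered this for general Banach $*$-algebras: a C\*-algebra is rigidly symmetric exactly when it is of type I. The case of group algebras, restated in [FGL, FL, FJM], remained open, even for discrete groups.

The main earlier results are the following.

- Discrete virtually nilpotent groups [LP] and locally compact nilpotent groups [Po] are rigidly symmetric.
- If $\mathcal B$ is symmetric and $A$ is of type I, then $\mathcal B\otimes_\gamma A$ is symmetric (Kugler [Ku]).
- The product of a symmetric group with an abelian or compact group is symmetric (see [Bo, LP]).
- The symmetric $ax+b$ group has a non-symmetric $L^1$-crossed product for a nontrivial action [FL]. As noted in [FJM], this does not decide the problem.
- A discrete group is symmetric if and only if it is FC-hypercentral (Omland [Om]).

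We settle the problem for locally compact groups and for discrete groups.

**Theorem A.** *There is a second countable, solvable, totally disconnected locally compact group $G$ with the following properties.*

1. *$L^1(G)$ is symmetric.*
2. *For a C\*-algebra $A$, the algebra $L^1(G)\otimes_\gamma A$ is symmetric if and only if $A$ is of type I.*
3. *There is a countable two-step nilpotent (hence symmetric) discrete group $\Gamma$ such that $G\times\Gamma$ is not symmetric.*

**Theorem B.** *Every symmetric discrete group is rigidly symmetric.*

A discrete group is *quasi-Hermitian* if all finitely supported self-adjoint functions have real spectrum in $\ell^1$. Groups of subexponential growth are quasi-Hermitian [Hu, Pl]. Samei and Wiersma [SW] proved that quasi-Hermitian groups are amenable, and that the elementary amenable ones have subexponential growth. We prove the full converse.

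**Theorem C.** *A discrete group is quasi-Hermitian if and only if all its finitely generated subgroups have subexponential growth.*

Theorem A is the main result. Its group is not compactly generated, and we do not settle the problem within the compactly generated or connected classes.

**Idea of the construction.** We build a group $H$ that behaves like a counter with infinitely many registers. Register $k$ holds up to $m_k$ fermions. A full register can be emptied while a fermion is created in a later register. A weight $w$ on $H$ grows exponentially as the counter runs.

Powers of a scalar function must create fermions by a fixed rule. Anticommutation kills such a rule before it can fill a register one fermion at a time, and the weight makes every alternative too expensive. Coefficients in a Clifford algebra cancel the signs, and then the counter runs. Finally, a Heisenberg extension converts $w$ into an ordinary $L^1$-norm. This last device is modelled on the non-symmetric four-dimensional Lie group of [LP].

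## 2. General facts and the proof of Theorem B

Write $r(a)$ for the spectral radius and $\|a\|_*$ for the largest C\*-seminorm. We identify group elements with point masses, and $L^1(G)\otimes_\gamma A$ with $L^1(G,A)$. We use three standard facts; see [Pa, §11.4] and [Ri, §4.7].

- **(S1)** $\mathcal B$ is symmetric if and only if $r(a)\le\|a\|_*$ for all $a$. In that case $r(a)=\lim\|a^n\|_*^{1/n}$.
- **(S2)** Symmetry passes to closed $*$-subalgebras and to quotients.
- **(S3)** If $\mathcal B$ is symmetric, every proper left ideal of its unitization $\mathcal B^1$ is annihilated by a state.

**Lemma 2.1.** *If $\mathcal B$ is not symmetric, there is an algebraically simple Banach $\mathcal B$-module $E$ such that every nonzero $\xi\in E$ is fixed by some $a\in\mathcal B$ with $\|a\|_*<1$.*

*Proof.* By (S1) and scaling, there is $a_0$ with $\|a_0\|_*<1=r(a_0)$ and $1\in\operatorname{Sp}(a_0)$. Since $1$ is a boundary point of the spectrum, $1-a_0$ lies in a maximal left ideal $I$ of $\mathcal B^1$. Put $E=\mathcal B^1/I$ and $\xi_0=1+I$, so that $a_0\xi_0=\xi_0$. Given $\xi\ne0$, choose $b,c\in\mathcal B^1$ with $c\xi=\xi_0$ and $b\xi_0=\xi$. Take $a=ba_0^nc$ with $n$ large. ∎

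If $\mathcal B=L^1(G)$, the module $E$ is essential, so it comes from a continuous isometric action of $G$. The next lemma adapts Poguntke's discretization argument [Po].

**Lemma 2.2.** *Let $G_1\to G_2$ be a continuous homomorphism of locally compact groups with dense image. If $G_1$ is symmetric, so is $G_2$.*

*Proof.* Otherwise take $E,\xi,a$ for $L^1(G_2)$ as in Lemma 2.1. The map $b\mapsto b\xi$ from $L^1(G_2)$ onto $E$ is open. Hence the closed absolutely convex hull of $G_1\xi$ is a neighbourhood of $0$. This hull lies in the closure of the image of the unit ball of $L^1(G_1)$. So $b\mapsto b\xi$ is also an open surjection $L^1(G_1)\to E$.

Apply (S3) to the annihilator of $\xi$. We get $\varphi\in E^*$ with $\varphi(\xi)=1$ such that $b\mapsto\varphi(b\xi)$ is positive on $L^1(G_1)$. The continuous function $g\mapsto\varphi(g\xi)$ is then positive definite on $G_1$, hence on $G_2$. Thus $1=\varphi(a\xi)\le\|a\|_*<1$, a contradiction. ∎

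The upper FC-central series of a discrete group $\Delta$ starts with $N_0=\{1\}$. The quotient $N_{\alpha+1}/N_\alpha$ consists of the elements of $\Delta/N_\alpha$ with finite conjugacy class, and one takes unions at limit ordinals. The group is *FC-hypercentral* if the series reaches $\Delta$.

**Proposition 2.3.** *If an FC-hypercentral group $\Delta$ acts on a C\*-algebra $A$, then the $\ell^1$-crossed product $\ell^1(\Delta,A)$ is symmetric.*

*Proof.* As in [FGL], the map $a\delta_g\mapsto(au_g)\delta_g$ is an isometric $*$-embedding into $\ell^1(\Delta)\otimes_\gamma(A\rtimes\Delta)$. So we may assume the action is trivial. Let $\|\cdot\|$ be the norm of $C_r^*(\Delta)\otimes_{\min}A$. Restriction to a coset of a subgroup is contractive for this norm. For a normal subgroup $N$, define the algebra norm
$$\|f\|_N=\sum_{gN\in\Delta/N}\|f1_{gN}\|,$$
and put $r_N(f)=\inf_n\|f^n\|_N^{1/n}$. These quantities decrease as $N$ grows. We have $r_{\{1\}}(f)=r(f)$ and $r_\Delta(f)\le\|f\|_*$. It therefore suffices to show that $r_{N_\alpha}(f)$ does not depend on $\alpha$.

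At a limit ordinal $\alpha$ we have $\|f\|_{N_\alpha}=\inf_{\beta<\alpha}\|f\|_{N_\beta}$, by approximation with finitely supported functions. Exchanging infima gives the same formula for $r_{N_\alpha}$.

Now let $N=N_\alpha$ and $N'=N_{\alpha+1}$. Write $f=f^0+f^1$ with $f^0$ finitely supported and $\|f^1\|_1<\delta$. Split $f^0$ along cosets of $N'$, and split $f^1$ into point masses. This gives $f=\sum_j\phi_j$ with $\sum_j\|\phi_j\|\le\|f\|_{N'}+2\delta$.

There is a finite set $S\subset N'/N$, invariant under conjugation by $\Delta$, such that each $\phi_j$ is supported modulo $N$ in a translate of $S$. A product of $n$ of the $\phi_j$ is then supported modulo $N$ in a translate of $S^n$. Hence
$$\|f^n\|_N\le|S^n|\,(\|f\|_{N'}+2\delta)^n.$$
The centre of $\langle S\rangle$ has finite index, so $|S^n|$ grows polynomially. Thus $r_N(f)\le\|f\|_{N'}$. Applying this to powers of $f$ gives $r_N(f)=r_{N'}(f)$. ∎

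**Proof of Theorem B.** A symmetric discrete group is FC-hypercentral by [Om]. Apply Proposition 2.3. ∎

## 3. Construction of the group

The groups in this section have a distinguished central involution $\varepsilon$. For a compact subgroup $C$ not containing $\varepsilon$, with Haar probability measure $\mu_C$, put
$$p_C=\tfrac12(1-\varepsilon)\mu_C.$$
This is a self-adjoint idempotent measure of norm one. Since $\varepsilon p_C=-p_C$,
$$\varepsilon\in C\cdot gCg^{-1}\quad\Longrightarrow\quad p_C\,g\,p_C=0.\tag{1}$$
We write $[n]=\{1,\dots,n\}$.

### 3.1. One register

Fix $m\ge2$. Choose anticommuting symmetric signed permutation matrices $\gamma_1,\dots,\gamma_m$ on $\mathbb C^{2^m}$, for example the Jordan–Wigner matrices. Consider the space
$$\ell^2(\mathbb Z/(m+2))^{\otimes m}\otimes\mathbb C^{2^m}.$$
Let $u_i$ be the cyclic shift $\delta_j\mapsto\delta_{j+1}$ in the $i$th factor, tensored with $\gamma_i$. Let $D_i$ be the group of diagonal sign matrices in the $i$th factor. Let $J_i\subset D_i$ consist of those with entry $1$ at positions $0$ and $1$.

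The $u_i$ and $D_i$ generate a finite metabelian group $F$, which contains $\varepsilon=-I$. Put $J=J_1\cdots J_m$. Let $P_n\subset F$ be the set of all products
$$\varepsilon^a j_0u_{i_1}j_1\cdots u_{i_n}j_n\qquad(j_0,\dots,j_n\in J).$$
In particular $P_0=J\cup\varepsilon J$.

**Lemma 3.1.** *The elements $a_i=p_Ju_ip_J$ satisfy $a_ia_j=-a_ja_i$ for all $i,j$, including $i=j$. If $x\in P_n$ with $0\le n\le m$, then $p_Jxp_J$ is zero or of the form $\pm a_{i_1}\cdots a_{i_n}$. The empty product means $p_J$.*

*Proof.* Suppose $u_i$ occurs $r$ times in $x$, where $2\le r\le m$. Then $xJ_ix^{-1}$ consists of the elements of $D_i$ equal to $1$ at $r$ and $r+1$. These positions are disjoint from $\{0,1\}$, so $p_Jxp_J=0$ by (1). In particular $a_i^2=0$.

Suppose the indices are distinct. Since $J_i$ commutes with $u_j$ for $j\ne i$, every factor from $J_i$ can be moved to one end of the product. Hence
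$$p_Jxp_J=\pm p_Ju_{i_1}\cdots u_{i_n}p_J=\pm a_{i_1}\cdots a_{i_n}.$$
Finally, $u_iu_j=\varepsilon u_ju_i$ for $i\ne j$. ∎

Let the compact group $Z=\{\pm1\}^{\mathbb Z}$ act diagonally on $\ell^2(\mathbb Z)$, and let $t\delta_j=\delta_{j+1}$. Let $H(m)$ be the group of operators
$$g=zt^n\otimes x\qquad(z\in Z,\ n\in\mathbb Z,\ x\in F).$$
It is the quotient of $(Z\rtimes\mathbb Z)\times F$ that identifies the two elements $-I$ with a single $\varepsilon$, and it carries the quotient topology. The components $z$ and $x$ are defined up to $\varepsilon$. Put
$$\deg g=n,\qquad Z^0=\{z:z_0=\dots=z_m=1\},\qquad K(m)=Z^0\times J.$$
Then $K(m)$ is a compact open subgroup not containing $\varepsilon$. By (1),
$$p_{K(m)}\,g\,p_{K(m)}=0\quad\text{if }|\deg g|>m.\tag{2}$$

Likewise, for any open subgroup $C\subset K(m)$, we have $p_Cgp_C=0$ when $|\deg g|$ is large. Since $\ker\deg$ is compact, the elements $p_Cgp_C$ span a finite-dimensional space. Let $d(m)$ be its dimension for $C=K(m)$.

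### 3.2. Infinitely many registers

Put $L_k=4k^3+2$. Choose $m_1,m_2,\dots$ recursively so that
$$m_k\ge k\,2^{2L_k+1}\prod_{j<k}d(m_j),\qquad (k+1)^2\,2^{L_{k+1}+1}\ \text{divides}\ m_k+1.\tag{3}$$
Set
$$T_1=2^{L_1+1},\qquad T_{k+1}=(m_k+1)T_k,\qquad c_k=T_k/k^2.$$
The sequence $c_k$ is increasing, and $c_k$ is a multiple of $2^{L_k+1}$.

Write $H_k=H(m_k)$ and $K_k=K(m_k)$. Let $F_k$ be the corresponding finite group, and put $\bar F_k=F_k/\langle\varepsilon\rangle$. Choose positive integers $M_k>2\sum_{j<k}M_jm_j$. Starting from $Q_0=1$, define recursively
$$\beta_k=kQ_{k-1}T_{k+1},\qquad s_k=\beta_k|\bar F_k|,\qquad Q_k=5\Big(\sum_{j\le k}(s_j+c_j)\Big)\Big(\sum_{j\le k}M_jm_j\Big).\tag{4}$$

Form the restricted product of the $H_k$ with respect to the $K_k$. The copies of $\varepsilon$ generate a discrete central subgroup. Let $H$ be the quotient in which all these copies are identified with one involution $\varepsilon$. Then $K=\prod_kK_k$ is a compact open subgroup of $H$ not containing $\varepsilon$.

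We write the $k$th component of $g\in H$ as $z^{(k)}t^{\deg_kg}\otimes x^{(k)}$. The *level* of $g$ is the largest $k$ such that $\deg_kg\ne0$ or $x^{(k)}\notin P_0$. It is $0$ if there is no such $k$. The elements of level at most $n$ form a subgroup containing $K$ and $\varepsilon$.

Let $\Delta\subset H$ be generated by the groups $F_k$, the periodic sequences in each copy of $Z$, and the shifts. It is dense in $H$. The generators of the first two kinds have finite conjugacy classes, and they generate a normal subgroup with abelian quotient. So $\Delta$ is FC-hypercentral. By Proposition 2.3 and Lemma 2.2,
$$L^1(H)\text{ is symmetric.}\tag{5}$$

### 3.3. The weight

For each $k$ we define two $H$-sets, which we call *strips*. Each is the product of $\mathbb Z$ with a finite fibre, and $H$ acts on the $\mathbb Z$-coordinate by translations.

*The first strip* is $X_k=\mathbb Z\times\bar F_k\times[\beta_k]$, with fibre size $s_k$. Define
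$$\tau_k(g)=\deg_kg+\sum_{j>k}M_j\deg_jg,\qquad g(n,y,i)=(n+\tau_k(g),\,x^{(k)}y,\,i).$$
Let $B_k\subset X_k$ consist of all points with $n>m_k$, together with those with $0\le n\le m_k$ and $y\in P_n/\langle\varepsilon\rangle$.

*The second strip* is
$$X_k'=\mathbb Z\times\mathcal E_k\times\{\pm1\}\times[c_k/2^{L_k+1}],$$
where $\mathcal E_k$ is the set of subsets of $\{0,\dots,L_k\}$ of even size. Its fibre size is $c_k$. An element $g$ acts through $z^{(k)}t^{\deg_kg}$. Here $t$ adds $1$ to the first coordinate, and
$$z(n,S,\sigma,i)=\Big(n,\,S,\,\sigma\prod_{j\in S}z_{n+j},\,i\Big).$$
Let $B_k'\subset X_k'$ consist of all points with $n>m_k-L_k$, together with those with $0\le n\le m_k-L_k$ and $\sigma=1$.

Let $X$ be the disjoint union of all strips, and let $B$ be the union of all $B_k$ and $B_k'$. Point stabilizers are open, $\varepsilon$ acts trivially, and $K$ preserves $B$. Put
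$$\ell_k(g)=|gB_k\triangle B_k|,\qquad \ell_k'(g)=|gB_k'\triangle B_k'|,$$
$$\ell(g)=\sum_k\big(\ell_k(g)+\ell_k'(g)\big)=|gB\triangle B|,\qquad w(g)=2^{\ell(g)/2}.$$
For each $g$, only finitely many terms of the sum are nonzero. Write $\ell_{\le n}$ and $\ell_{>n}$ for the sums over $k\le n$ and $k>n$. All these length functions are subadditive, invariant under inversion, and $K$-bi-invariant. Let $\|\cdot\|_w$ and $r_w$ be the norm and spectral radius of the Beurling algebra $L^1(H,w)$.

Comparing $B_k$ and $B_k'$ with the half-strips $\{n\ge0\}$ gives
$$|B_k\setminus gB_k|-|gB_k\setminus B_k|=s_k\tau_k(g),\tag{6}$$
$$\ell_k(g)\le s_k(|\tau_k(g)|+4m_k),\qquad c_k|\deg_kg|\le\ell_k'(g)\le c_k(|\deg_kg|+4m_k).\tag{7}$$

**Lemma 3.2.** *If $\deg_kg=1$ and $z^{(k)}$ is not constant on the interval $[L_k,m_k-L_k]$, then $\ell_k'(g)\ge2kT_k$.*

*Proof.* Let $z=z^{(k)}$. A sign change in this interval lies in $L_k$ windows $[n,n+L_k]$ with $0\le n\le m_k-L_k$. For each such $n$, the map $S\mapsto\prod_{j\in S}z_{n+j}$ is a nontrivial character of the group $(\mathcal E_k,\triangle)$. So the fibre over $n$ contributes $c_k/2$ to $|zB_k'\triangle B_k'|$. Since $|tB_k'\triangle B_k'|=c_k$, we get $\ell_k'(g)\ge(L_k-2)c_k/2=2kT_k$. ∎

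### 3.4. The Heisenberg extension

Let $V$ be the group of functions $X\to\mathbb F_2$ whose support has finitely many points outside $B$. We topologize it so that $V_0=\mathbb F_2^B$ is compact and open, and give $V_0$ Haar measure $1$. The dual group $\widehat V$ has the same description with $X\setminus B$ in place of $B$. The group $H$ acts continuously on both.

Let $U$ be the Heisenberg group generated by translations and multiplications by characters, acting on functions on $V$. It is a central extension of $W=V\times\widehat V$ by $\{\pm I\}$. Define
$$G=(U\rtimes H)/\langle(-I,\varepsilon)\rangle.$$
This group is second countable, solvable, totally disconnected and locally compact. It contains $U$ and $H$, which share the element $\varepsilon$.

Translations by $V_0$ and multiplications by characters in $V_0^\perp$ generate a compact open abelian subgroup $\Lambda$ of $U$. It is normalized by $K$. Put $q=p_\Lambda$.

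For $s=1,2$, the group $U\rtimes H$ acts isometrically on $L^s(V)$, with
$$\rho_s(h)\xi=|hV_0|^{-1/s}\,\xi\circ h^{-1}\qquad(h\in H).$$
Let $\pi$ be a unitary representation of $H$ on $\mathcal H$ with $\pi(\varepsilon)=-1$. Then $\pi_s=\rho_s\otimes\pi$ is an isometric representation of $G$ on $L^s(V;\mathcal H)$. The range of $\pi_s(q)$ is $1_{V_0}\otimes\mathcal H$, which we identify with $\mathcal H$.

**Lemma 3.3.** *For $h\in H$ put $\theta(h)=w(h)\,qhq$.*

1. *$\theta(h)\theta(h')=\theta(hh')$ and $\theta(h)^*=\theta(h^{-1})$. In particular, $\theta(h)$ is a contraction in every unitary representation of $G$.*
2. *For $u\in U$ we have $quhq=\lambda\,qhq$ for a scalar $\lambda$ with $|\lambda|\le1$.*
3. *On $\mathcal H$ we have $\pi_2(\theta(h))=\pi(h)$ and $\pi_1(qhq)=2^{-|hB\setminus B|}\pi(h)$.*

*Proof.* We have $\rho_s(q)\xi=(\int_{V_0}\xi)\,1_{V_0}$, and
$$|hV_0|=2^{|hB\setminus B|-|B\setminus hB|},\qquad |hV_0\cap V_0|=2^{-|B\setminus hB|}.$$
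These formulas give the third assertion.

Put $\Omega_h=\rho_2(h)1_{V_0}$ and $\Omega=1_{V_0}$. Then
$$|\langle u\Omega_h,\Omega\rangle|\le\langle\Omega_h,\Omega\rangle=1/w(h).$$
Write $quhq=(qu\cdot hqh^{-1})h$. The bracket lies in $(1-\varepsilon)L^1(U)$. On this algebra $\rho_2$ is faithful, by the Stone–von Neumann–Mackey theorem. The image of the bracket is $\langle u\Omega_h,\Omega\rangle$ times the rank-one operator $\Omega\Omega_h^*$. This proves the second assertion.

It also shows that $\theta(h)=e_hh$ with $\rho_2(e_h)=\Omega\Omega_h^*$. By faithfulness, $e_h(he_{h'}h^{-1})=e_{hh'}$, so $\theta$ is multiplicative. The formula for the adjoint is immediate, and $\theta(h)^*\theta(h)=q$. ∎

## 4. The main estimate

The subgroups $K'=\prod_kK_k'$, where $K_k'$ is open in $K_k$ and $K_k'=K_k$ for $k>k_0$, form a neighbourhood basis at $1$ in $H$. Fix one of them and put $p=p_{K'}$.

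**Proposition 4.1.** *Every $f\in pL^1(H,w)p$ has the same spectral radius in $L^1(H,w)$ as in $L^1(H)$.*

*Proof.* It suffices to prove $r_w(f)\le\|f\|_1$, and then apply this to powers of $f$.

Call $g\in H$ *active* if $pgp\ne0$. By §3.1 there is $R\ge1$ such that every active $g$ satisfies $|\deg_kg|\le Rm_k$ for all $k$, and $|\deg_kg|\le m_k$ for $k>k_0$. Decomposing $f$ along cosets of $K'$, write
$$f=\sum_g\lambda_g\,pgp,\qquad\sum_g|\lambda_g|\le\|f\|_1,\qquad\sum_g|\lambda_g|w(g)\le\|f\|_w.$$
The sum runs over countably many active elements, which we call *letters*.

**Step 1: cutoffs and types.** Let $C_0$ be the product, over $j\le k_0$, of the dimensions of $\operatorname{span}(p_{K_j'}H_jp_{K_j'})$. Fix $\omega>0$ and an integer $n_1\ge\max(k_0,4C_0)$. Choose $n_2>n_1$, and then $n_3\ge2n_2$, such that
$$8n_2^2\Big(\frac23\Big)^{n_2}+\frac1{n_2}\le\frac1{n_1Q_{n_1}},\qquad 2^{T_{2n_2}}\sum_{\operatorname{level}(g)>n_3}|\lambda_g|w(g)\le1.\tag{8}$$
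Below, $C$ denotes constants that may depend on all these choices, but not on the exponent $N$.

A letter is *low* if its level is at most $n_1$, and *high* if its level exceeds $n_3$. A letter of level $k$ with $n_1<k\le n_3$ is *good* if $\deg_kg\ge1$ and $x^{(k)}\in P_{\deg_kg}$. Otherwise it is *bad*. A good letter of level $k$ is

- *long* if $\deg_kg\ge2$;
- *blind* if $\deg_kg=1$ and $z^{(k)}$ is constant on $[L_k,m_k-L_k]$;
- *sighted* otherwise.

The *types* are low, high, and, for each $k$ in this range, bad, long, blind and sighted of level $k$. Split $f=\sum_{\mathsf t}f_{\mathsf t}$ according to type.

Call a word $g_1,\dots,g_N$ *admissible* if its types satisfy $f_{\mathsf t_1}\cdots f_{\mathsf t_N}\ne0$. Then
$$f^N=\sum_{\text{admissible words}}\lambda_{g_1}\cdots\lambda_{g_N}\;pg_1pg_2\cdots pg_Np.\tag{9}$$
For a word, let $\nu_k$ be one plus the number of its letters of level at least $k$. Let $b_k$ and $e_k$ be the numbers of its bad and sighted letters of level $k$.

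**Step 2: cancellation.** We claim that every admissible word satisfies, for $n_1<k\le n_3$,
$$\nu_k\le(m_k+1)(\nu_{k+1}+b_k),\qquad\nu_k\le\tfrac23(m_k+1)(\nu_{k+1}+b_k)+e_k.\tag{10}$$

The letters of level greater than $k$ and the bad letters of level $k$ cut the word into $\nu_{k+1}+b_k$ *runs*, some possibly empty. Suppose a run contains $n'$ blind, $n''$ sighted and $n'''$ long letters of level $k$. Its other letters have lower level. By (2),
$$n'+n''+2n'''\le m_k,\tag{11}$$
since otherwise every word with these types would have product zero.

We show next that $n'\le m_k/4$. For a letter $g$ of level at most $k$ there is a factorization
$$pgp=\pm\Big[\prod_{j<k}p_{K_j'}g^{(j)}p_{K_j'}\cdot p_{Z^0}z^{(k)}t^{\deg_kg}p_{Z^0}\Big]\,\Big[p_Jx^{(k)}p_J\Big]\,\Big[g^{(>k)}p_{K_{>k}}\Big].$$
Here $Z^0$ and $J$ belong to register $k$, the $g^{(j)}$ are the components of $g$, and $>k$ indicates the product over the later registers.

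The three brackets lie in three mutually commuting subalgebras of the measure algebra of $H$. The third bracket lies in a commutative algebra $\mathcal D$, because in the later registers $g$ has components in the abelian groups $Z\times J$. For every type allowed in a run, Lemma 3.1 shows that the second bracket is zero or a signed monomial in $a_1,\dots,a_{m_k}$.

For a blind letter of level $k$, the second bracket is $\pm a_i$. Moreover $p_{Z^0}z^{(k)}tp_{Z^0}$ depends only on the restriction of $z^{(k)}$ to $[0,m_k]$, and there are at most $2^{2L_k+1}$ such restrictions. By (3), the first brackets of all these blind letters span a space of dimension
$$d\le C_0\,2^{2L_k+1}\prod_{j<k}d(m_j)\le m_k/4.$$
Choose a basis $v_1,\dots,v_d$ of this space. The part of $f$ of this type is then
$$\sum_{l=1}^dv_ly_l,\qquad y_l=\sum_{i=1}^{m_k}a_i\zeta_{l,i},\quad\zeta_{l,i}\in\mathcal D.$$

Each $y_l$ anticommutes with every $a_i$ and every $y_{l'}$. It commutes with the first and third algebras, and $y_l^2=0$. In the product of the $f_{\mathsf t}$ along the run, expand the blind factors of level $k$ as above, and expand all other factors into letters. If $n'>d$, every term contains some $y_l$ twice and therefore vanishes. So admissibility gives $n'\le m_k/4$.

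Put $n=n'+n''+n'''$. By (11), $n\le m_k$ and $2n\le\frac54m_k+n''$. Since $m_k\ge8$, it follows that
$$n+1\le m_k+1,\qquad n+1\le\tfrac23(m_k+1)+n''.$$
The sum of $n+1$ over all runs is $\nu_k$. This proves (10).

**Step 3: two norm estimates.** The product $\Pi=pg_1p\cdots pg_Np$ is an average of measures $pgp$ with $g\in g_1K'g_2\cdots K'g_N$. Only active $g$ contribute.

For the first estimate, put $\tilde w(g)=2^{\ell_{>n_1}(g)/2}$ if $g$ is low, and $\tilde w(g)=w(g)$ otherwise. By (4) and (7), an active element of level at most $n_1$ has $\ell_{\le n_1}\le RQ_{n_1}$. A word contains at most $\nu_{n_1+1}$ maximal stretches of low letters. Apply the averaging description to each stretch, and use subadditivity of $\ell_{>n_1}$. This gives
$$\|\Pi\|_w\le2^{RQ_{n_1}\nu_{n_1+1}/2}\prod_i\tilde w(g_i).\tag{12}$$

For the second estimate, consider the homomorphism $\iota=\sum_{k\le n_3}s_k\tau_k$ from $H$ to $\mathbb Z$. Let $\chi$ be the indicator function of $\{\iota\ge0\}$. On active elements, each $\tau_k$ with $k\le n_3$ differs from $\sum_{j>n_3}M_j\deg_j$ by a bounded amount. So (7) gives $\ell_{\le n_3}(g)\le|\iota(g)|+C$ for active $g$. Define
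$$\kappa(g)=\sum_{k\le n_3}\Big(|gB_k\setminus B_k|+\tfrac12\ell_k'(g)\Big).$$
By (6), $\iota+\ell_{>n_3}=\ell-2\kappa$. The left side is subadditive. Hence the pointwise product $\chi\Pi$ satisfies
$$\|\chi\Pi\|_w\le C\prod_iw(g_i)2^{-\kappa(g_i)}.\tag{13}$$

**Step 4: cheap admissible words are mostly low.** Define the *cost* of a letter to be $\kappa(g)$, increased by $T_{2n_2}$ if the letter is high. For $n_1<k\le n_3$ we have three lower bounds.

- A good letter of level $k$ costs at least $c_k/2$, by (7).
- A sighted letter of level $k$ costs at least $kT_k$, by Lemma 3.2.
- A bad letter of level $k$ costs at least $\beta_k$. Indeed, $\tau_k(g)=\deg_kg\le m_k$, so it moves all the points $(0,1,i)\in B_k$, $i\in[\beta_k]$, out of $B_k$.

In particular, every letter of level at least $2n_2$ costs at least $c_{2n_2}/2$.

Consider an admissible word of total cost at most $\omega N$, and put $\Phi_k=T_k\nu_k$. The cost bounds and (4) give
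$$\Phi_{2n_2}\le T_{2n_2}+8n_2^2\omega N,\qquad\sum_{n_1<k\le n_3}T_{k+1}b_k\le\frac{\omega N}{n_1Q_{n_1}},\qquad\sum_{n_2\le k\le n_3}T_ke_k\le\frac{\omega N}{n_2}.$$
Multiplying (10) by $T_k$ gives
$$\Phi_k\le\Phi_{k+1}+T_{k+1}b_k,\qquad\Phi_k\le\tfrac23\Phi_{k+1}+T_{k+1}b_k+T_ke_k.$$
Use the first inequality for $n_1<k<n_2$, and the second for $n_2\le k<2n_2$. Together with (8), this yields
$$\nu_{n_1+1}\le\Phi_{n_1+1}\le\frac{2\omega N}{n_1Q_{n_1}}+C.\tag{14}$$

**Step 5: conclusion.** In (9), estimate the words of cost greater than $\omega N$ by (13) and the second half of (8). Estimate the remaining words by (12) and (14). We obtain
$$\|\chi f^N\|_w\le C\,2^{-\omega N}(\|f\|_w+1)^N+C\,2^{R\omega N/n_1}\Big(\sum_g|\lambda_g|\tilde w(g)\Big)^N.$$

Level, $w$ and $\tilde w$ are invariant under inversion. So the same bound holds, with the same cutoffs, for $f^*=\sum\bar\lambda_g\,pg^{-1}p$. Since $\iota(g^{-1})=-\iota(g)$, this bounds $\|(1-\chi)f^N\|_w$ as well. Therefore
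$$r_w(f)\le\max\Big\{2^{-\omega}(\|f\|_w+1),\ \ 2^{R\omega/n_1}\sum_g|\lambda_g|\tilde w(g)\Big\}.$$
As $n_1\to\infty$, we have $\tilde w(g)\to1$ for each $g$, and always $\tilde w\le w$. By dominated convergence, the second entry tends to $\sum|\lambda_g|\le\|f\|_1$. Now let $\omega\to\infty$. ∎

## 5. The algebra $L^1(G)$ is symmetric

**Lemma 5.1.** *The group $G/\langle\varepsilon\rangle=W\rtimes(H/\langle\varepsilon\rangle)$ is symmetric.*

*Proof.* By Lemma 2.2 it suffices to treat $W\rtimes\Delta$, with $\Delta$ discrete. Its group algebra is $\ell^1(\Delta,L^1(W))$. Let $\|f\|'=\sum_h\|\widehat{f(h)}\|_\infty$ be the norm of the image of $f$ in $\ell^1(\Delta,C^*(W))$. The latter algebra is symmetric by Proposition 2.3. So it suffices to prove $r(f)\le\|f\|'$: applied to powers, this gives $r(f)\le\|f\|_*$.

View $W$ as a group of $\mathbb F_2$-valued functions on $X\sqcup X$, and put $\tilde B=B\sqcup(X\setminus B)$. Given $\delta>0$, write $f=f^0+f^1$ with $\|f^1\|_1<\delta$, where all values of $f^0$ are supported in $\mathbb F_2^{S_1}$ and invariant under $\mathbb F_2^{S_0}$. Here $S_0\subset\tilde B\subset S_1$ and $S_1\setminus S_0$ is finite.

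Only finitely many strips meet $S_1\setminus S_0$. On each of them, $S_0$ contains a half-strip, and $S_1$ is contained in a half-strip pointing in the same direction. Since $H$ translates the $\mathbb Z$-coordinate,
$$\Big|\bigcup_ih_iS_1\setminus\bigcup_ih_iS_0\Big|$$
is bounded uniformly over all finite families $(h_i)$ in $H$.

Consequently, any convolution product $b$ of $H$-conjugates of values of $f^0$ is supported in a compact open subgroup and invariant under a subgroup of uniformly bounded index in it. Thus $\|b\|_1\le C\|\hat b\|_\infty$, with $C$ independent of the number of factors.

Expand $(f^0+f^1)^N$ and use commutativity of $W$ to collect the factors coming from $f^0$. This gives $\|f^N\|_1\le C(\|f\|'+2\delta)^N$, and the claim follows. ∎

**Proof of Theorem A(1).** Suppose $L^1(G)$ is not symmetric, and take $E$ as in Lemma 2.1. By simplicity, $\varepsilon$ acts on $E$ as $1$ or as $-1$. The first case contradicts Lemma 5.1 and (S1). So $\varepsilon$ acts as $-1$.

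The compact abelian group $\Lambda$ has a nonzero eigenvector in $E$. Every character of $\Lambda$ is given by the commutator with some element of $U$. Translating the eigenvector by that element gives a nonzero $\Lambda$-fixed vector. For $K'$ small enough, $p=p_{K'}$ does not annihilate this vector. Since $p$ commutes with $q$, the projection $e=qp\in L^1(G)$ fixes some $\xi\ne0$.

By Lemma 2.1 there is $y\in eL^1(G)e$ with $y\xi=\xi$ and $\|y\|_*<1$.

By Lemma 3.3(1), the map
$$\Theta(f)=\int_Hf(h)\theta(h)\,dh$$
is a contractive homomorphism $pL^1(H,w)p\to eL^1(G)e$. It satisfies $\Theta(php)=w(h)\,ehe$. Every element of $eL^1(G)e$ is a combination of elements $euhe$, with $u\in U$ and $h\in H$, with absolutely summable coefficients. So $\Theta$ is onto, by Lemma 3.3(2).

Write $y=\Theta(f)$. Since $\varepsilon f=-f$, Lemma 3.3(3) gives $\|f\|_{C^*(H)}\le\|y\|_*$. By Proposition 4.1 and (5),
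$$1\le r(y)\le r_w(f)=r_{L^1(H)}(f)\le\|f\|_{C^*(H)}\le\|y\|_*<1.$$
This is a contradiction. ∎

## 6. Failure of rigid symmetry

Let $\mathfrak A=\bigotimes_k\mathrm{Mat}_{2^{m_k}}(\mathbb C)$ be the CAR algebra. Let $\gamma_{k,i}'$ be the copy of $\gamma_i$ in its $k$th factor. These unitaries generate a countable group $\Gamma$ with central commutator subgroup $\{\pm1\}$.

In $H\times\Gamma$ define
$$v_{k,i}=(t\otimes u_i,\ \gamma_{k,i}'),\qquad h_{k,i}=v_{k,i}\prod_{j<k}(v_{j,1}\cdots v_{j,m_j})^{-1},$$
where $t\otimes u_i$ is taken in $H_k$. Level, weight and the action on $X$ refer to the $H$-component. Take $p=p_K$ and $e=qp$, and put
$$f=\sum_{k\ge1}\frac{2^{-k}}{m_k}\sum_{i=1}^{m_k}e\,h_{k,i}\,e\ \in L^1(G\times\Gamma).$$
The coefficients sum to $1$. Let $\tilde f$ be the image of $f$ under the natural contractive $*$-homomorphism $L^1(G\times\Gamma)\to L^1(G,\mathfrak A)$.

**Lemma 6.1.** $\lim_N\|f^N\|_*^{1/N}=0$.

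*Proof.* Consider a word $h_1,\dots,h_N$ in the elements $h_{k,i}$. By Lemma 3.3(1), the product $eh_1e\cdots eh_Ne$ has C\*-norm at most $\prod_iw(h_i)^{-1}$. It vanishes if $ph_1p\cdots ph_Np$ does.

For a nonzero product, (2) allows at most $m_k$ letters of level $k$ in any stretch containing no letter of higher level. With $\nu_k$ as in §4, this gives $\nu_k\le(m_k+1)\nu_{k+1}$. Since $\nu_1=N+1$, we get $\nu_k\ge N/T_k$.

By (6), a letter of level $j\ge k$ has $\ell\ge s_j\ge\beta_k$. Hence, for every $k$,
$$\|f^N\|_*\le2^{-\beta_k(N/T_k-1)/2}.$$
Since $\beta_k/T_k\to\infty$, the lemma follows. ∎

**Lemma 6.2.** $r(\tilde f)>0$.

*Proof.* We first compute $|h_{k,i}B\setminus B|$.

For $j<k$, the choice of $M_k$ gives $\tau_j(h_{k,i})>m_j$, so $h_{k,i}B_j\subset B_j$. The same inclusion holds for $j=k$, because $u_iP_n\subset P_{n+1}$. On $X_j'$, the element $h_{k,i}$ acts as $t^{-m_j}$ if $j<k$, and as $t$ if $j=k$. Here $tB_j'\subset B_j'$, with a difference of $c_j$ points. On all strips with $j>k$ it acts trivially. Thus
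$$|h_{k,i}B\setminus B|=\sum_{j<k}c_jm_j.\tag{15}$$

Next we construct a representation. Tensor the defining Hilbert space of $H_k$ with a second copy of $\mathbb C^{2^{m_k}}$, on which the $k$th factor of $\mathfrak A$ acts. Let $\eta_k\in\mathbb C^{2^{m_k}}\otimes\mathbb C^{2^{m_k}}$ be the normalization of $\sum_b\delta_b\otimes\delta_b$. Since $\gamma_i$ is real orthogonal, $(\gamma_i\otimes\gamma_i)\eta_k=\eta_k$. This identity removes the fermionic signs.

For $I\subset[m_k]$ put
$$\xi_{k,I}=\delta_{|I|}\otimes\bigotimes_{i=1}^{m_k}\delta_{1_I(i)}\otimes\eta_k.$$
These unit vectors are fixed by $K_k$. Let $\mathcal H$ be the infinite tensor product of these spaces along the vectors $\xi_{k,\emptyset}$. It carries a continuous unitary representation $\pi$ of $H$ with $\pi(\varepsilon)=-1$, and a commuting representation of $\mathfrak A$.

Consider the orthonormal vectors $\bigotimes_k\xi_{k,I_k}$, where almost all $I_k$ are empty. Suppose $I_j=[m_j]$ for all $j<k$ and $i\notin I_k$. Then $ph_{k,i}p$ empties the registers $j<k$ and adds $i$ to $I_k$, with coefficient $+1$. In every other case it gives zero, because $h_{k,i}$ moves some cyclic coordinate out of $\{0,1\}$, and $p$ kills the resulting vector.

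The algebra $L^1(G,\mathfrak A)$ acts contractively on $L^1(V;\mathcal H)$ through $\pi_1$. By Lemma 3.3(3) and (15), $\tilde f$ acts on the subspace $\mathcal H$ as
$$\sum_k\frac{2^{-k}}{m_k}\Big(\prod_{j<k}2^{-c_jm_j}\Big)\sum_i p\,h_{k,i}\,p.$$
This operator has nonnegative matrix entries on the vectors above.

Start with all registers empty. After $N=T_{n+1}/T_1-1$ steps, exactly the first $n$ registers are full. Register $k\le n$ has been filled $T_{n+1}/T_{k+1}$ times, each time in any of $m_k!$ orders, and it has been emptied one time fewer. Using $m!\ge(m/4)^m$, we get
$$\|\tilde f^N\|\ge\prod_{k\le n}\Big(m_k!\,\Big(\frac{2^{-k-c_k}}{m_k}\Big)^{m_k}\Big)^{T_{n+1}/T_{k+1}}\ge2^{-\Sigma\,T_{n+1}},\qquad\Sigma=\sum_k\frac{k+2+c_k}{T_k}.$$
The series converges, because $c_k/T_k=k^{-2}$ and $T_k\ge2^k$. Letting $n\to\infty$ gives $r(\tilde f)\ge2^{-\Sigma\,T_1}>0$. ∎

**Proof of Theorem A(2) and A(3).** We have $r(f)\ge r(\tilde f)>0$ and $\|\tilde f^N\|_*\le\|f^N\|_*$. By Lemma 6.1 and (S1), neither $L^1(G\times\Gamma)$ nor $L^1(G,\mathfrak A)$ is symmetric. This proves A(3).

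If $A$ is not of type I, the Glimm–Sakai theorem [Pe, §6.7] gives a C\*-subalgebra $A_0\subset A$ with quotient $\mathfrak A$. Then $L^1(G,A_0)$ is a closed $*$-subalgebra of $L^1(G,A)$ with quotient $L^1(G,\mathfrak A)$. By (S2), $L^1(G,A)$ is not symmetric.

If $A$ is of type I, then $L^1(G,A)$ is symmetric by A(1) and Kugler's theorem. This proves A(2). ∎

## 7. Proof of Theorem C

Subexponential growth implies the quasi-Hermitian property [Hu, Pl]. Conversely, let $\Delta$ be a quasi-Hermitian discrete group, with left regular representation $\lambda$. By [SW, Theorem 1.4], every finitely supported $f$ has the same spectrum in $\ell^1(\Delta)$ as in $C_r^*(\Delta)$. In particular $r(f)\le\|\lambda(f)\|$.

Let $S\subset\Delta$ be finite and nonempty. Put $n=|S|$ and
$$h(S)=\lim_N\tfrac1N\log|S^N|=\inf_N\tfrac1N\log|S^N|.$$
For a matrix $z$ in the torus $\mathbb T^{S\times S}$, define
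$$f_z=\sum_{s,t\in S}z_{s,t}\,\delta_{st}.$$
We integrate over this torus with Haar probability measure.

*Lower bound.* For $g\in S^{2N}$, the coefficient $f_z^N(g)$ is a nonzero polynomial in $z$ with integer coefficients. Such a polynomial has Mahler measure at least one, by Jensen's formula and induction on the number of variables. That is, $\int\log|f_z^N(g)|\,dz\ge0$. By concavity of the logarithm,
$$\int\log\|f_z^N\|_1\,dz\ge\log|S^{2N}|+\frac1{|S^{2N}|}\sum_{g\in S^{2N}}\int\log|f_z^N(g)|\,dz\ge2N\,h(S).$$
Along $N=2^j$, the functions $\frac1N\log\|f_z^N\|_1$ are bounded above and decrease to $\log r(f_z)$. Therefore
$$\int\log r(f_z)\,dz\ge2h(S).$$

*Upper bound.* The operator $\lambda(f_z)$ is the product of the row $(\lambda(s))_s$, the matrix $z$ and the column $(\lambda(t))_t$. So $\|\lambda(f_z)\|\le n\|z\|$, where $\|z\|$ is the operator norm. Also
$$\int\|z\|^4\,dz\le\int\operatorname{Tr}\big((zz^*)^2\big)\,dz=2n^3-n^2.$$
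Hence $\int\log\|\lambda(f_z)\|\,dz\le\frac74\log n+1$.

Combining the two bounds gives $2h(S)\le\frac74\log|S|+1$. Apply this to $S^j$, for which $h(S^j)=jh(S)$. Dividing by $j$ and letting $j\to\infty$ gives $2h(S)\le\frac74h(S)$. Thus $h(S)=0$ for every finite $S$. ∎
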